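\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\supp}{Supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{principle}{Guiding principle}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}

\title[Rigidity of Hamiltonian groups]{Rigidity of homomorphisms between groups of Hamiltonian diffeomorphisms}
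\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ and $N$ be closed symplectic manifolds. We show that every non-trivial homomorphism of abstract groups $\Ham(M)\to\Symp(N)$ has a geometric origin: it comes with a continuous equivariant map from $N$ to a symmetric power of $M$, and it transports a Hamiltonian by taking weighted sums of its values. As applications, we answer the symplectic form of Ghys's question on embeddings between diffeomorphism groups, classify all such homomorphisms when $\dim N<2\dim M$, and prove that all of them are Lipschitz for Hofer's metric. For closed surfaces, $\Ham(M)$ embeds into $\Ham(N)$ if and only if $N$ covers $M$.

We also treat volume-preserving and contact diffeomorphisms. The central step is to show that, in an arbitrary action of one of these groups on a space of finite dimension, all stabilisers are confined subgroups.
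\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{From abstract homomorphisms to Hamiltonians}
This paper studies the ways in which one group of Hamiltonian diffeomorphisms can sit inside another. Homomorphisms are always homomorphisms of abstract groups, with no assumption of continuity or measurability. Closed manifolds are assumed connected and of positive dimension.

Ghys \cite{Ghys} asked whether an embedding of $\Diff_0^\infty(M)$ into $\Diff^\infty_0(N)$ forces $\dim M\le\dim N$. Hurtado \cite{Hur} proved that it does, and described the embeddings in equal dimension. The question makes sense for each of the other classical simple groups of diffeomorphisms, which preserve a symplectic form, a volume form or a contact structure. As far as we know, it has remained open for all three. We answer it for all three, and in the symplectic case we obtain a formula for every homomorphism, in every dimension.

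Let $(M,\omega)$ be a closed symplectic manifold. A time-dependent Hamiltonian $f$ is \textbf{normalised} if each $f_t$ has mean zero. We write $\phi_f^t$ for its flow, and $\Ham(M)$ for the group of all the maps $\phi^1_f$. For $k\ge1$, the \textbf{symmetric power} $M^{[k]}$ is the space of non-empty subsets of $M$ with at most $k$ points, with the Hausdorff metric.

\begin{principle}
If $\Ham(M)$ acts on a closed symplectic manifold, then each point of that manifold behaves like a finite system of weighted points of $M$.
\end{principle}

For isomorphisms this is classical, and our results recover it.

\begin{cor}[Banyaga's Isomorphism Theorem \cite{Ban88}]\label{c-isom}
Every isomorphism $\Ham(M)\to\Ham(N)$ is induced by a diffeomorphism which preserves the symplectic forms up to a constant factor.
\end{cor}

Reconstruction arguments use the structure of both groups, and say little about a homomorphism whose image is unknown. Our main result deals with this situation.

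\begin{thm}[Structure Theorem]\label{t-main}
Let $M,N$ be closed symplectic manifolds and let $\rho\colon\Ham(M)\to\Symp(N)$ be a non-trivial homomorphism. Then there exist
\begin{enumerate}[label=(\roman*)]
\item an integer $k\ge1$ such that $k\dim M\le\dim N$,
\item a continuous equivariant surjection $Q\colon N\to M^{[k]}$,
\item a bounded invariant family of real weights $c(y,x)$, for $y\in N$ and $x\in Q(y)$,
\end{enumerate}
with the following property. For every normalised Hamiltonian $f$ on $M$, the function
\begin{equation}\label{e-main}
\widehat f_t(y)=\sum_{x\in Q(y)}c(y,x)\,f_t(x)
\end{equation}
is a smooth normalised Hamiltonian on $N$, and $\rho(\phi^t_f)=\phi^t_{\widehat f}$. The data $k,Q,c$ are determined by $\rho$.
\end{thm}

\begin{remarks}\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The model is the diagonal action on $M^k$ with the form $c_1\omega\oplus\dots\oplus c_k\omega$, where $c_i\neq0$. This is the phase space of $k$ point vortices \cite{MW}. It shows that the bound in (i) is sharp. When points collide their weights add up, and may cancel.
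\item When $\dim N\ge2\dim M$, the theorem describes the homomorphisms but does not list the manifolds $N$ that admit one. We leave that problem open.
\end{enumerate}
\end{remarks}

The \textbf{Hofer norm} of $g\in\Ham(M)$ is the infimum of $\int_0^1(\max f_t-\min f_t)\,dt$ over all $f$ with $\phi^1_f=g$.

\begin{cor}\label{c-hofer}
Every homomorphism $\Ham(M)\to\Symp(N)$ takes values in $\Ham(N)$ and is Lipschitz for the Hofer norms.
\end{cor}

\subsection{Some concrete cases}
If $\dim N<2\dim M$ then $k=1$, and the description becomes a classification. We call \textbf{weighted fibration} a pair of smooth maps $q\colon N\to M$ and $c\colon N\to\R\setminus\{0\}$ such that
\begin{equation}\label{e-fibration}
\{c,f\circ q\}=0,\qquad c\,\{f\circ q,h\circ q\}=\{f,h\}\circ q\qquad\text{for all }f,h\in C^\infty(M).
\end{equation}
We say that it \textbf{closes up} if the Hamiltonian $c\cdot(f\circ q)$ has trivial time-one map whenever the normalised Hamiltonian $f$ does.

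\begin{thm}\label{t-low}
Let $(M,\omega)$ and $(N,\Omega)$ be closed symplectic manifolds with $\dim N<2\dim M$. The formula $\widehat f=c\cdot(f\circ q)$ gives a bijection between weighted fibrations that close up and non-trivial homomorphisms $\Ham(M)\to\Symp(N)$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item if $\dim N<\dim M$, there are none;
\item if $\dim N=\dim M$, they correspond to the coverings $q\colon N\to M$ such that $\Omega$ is a constant multiple of $q^*\omega$;
\item if $\dim N>\dim M$ and $b_2(N)=1$, there are none.
\end{enumerate}
\end{thm}

For example, if $b<2a$ then $\Ham(\mathbb{CP}^a)$ embeds into $\Ham(\mathbb{CP}^b)$ only for $b=a$. For surfaces we obtain the following.

\begin{cor}\label{c-surfaces}
Let $\Sigma_g,\Sigma_h$ be closed surfaces of genus $g$ and $h$, with area forms. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\Ham(\Sigma_g)$ embeds into $\Ham(\Sigma_h)$.
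\item $\Ham(\Sigma_g)$ embeds into the group of area-preserving homeomorphisms of $\Sigma_h$.
\item $\Sigma_h$ covers $\Sigma_g$; that is, either $g=h$, or $g,h\ge2$ and $g-1$ divides $h-1$.
\end{enumerate}
\end{cor}

\subsection{Volume forms and contact structures}
Much of the proof works in three geometries at once. From now on $M$ is a closed manifold of dimension $m$, and the simple group $\A=\A(M)$ of $C^\infty$ diffeomorphisms is one of the following.
\begin{itemize}
\item[(S)] $M$ is symplectic and $\A=\Ham(M)$.
\item[(V)] $M$ has a volume form, $m\ge3$, and $\A$ is the kernel of the flux homomorphism on $\Diff_0(M,\mathrm{vol})$.
\item[(C)] $M$ has a cooriented contact structure $\xi$, $m\ge3$, and $\A$ is the identity component of the group of contactomorphisms.
\end{itemize}
Each connected open set $U\subset M$ has its own compactly supported group $\A(U)\le\A$, defined in \S\ref{s-prel}. We write $\Conf_k(M)$ for the space of subsets of $M$ with exactly $k$ points.

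\begin{thm}[Support Theorem]\label{t-support}
Let $Y$ be a locally compact, separable metrisable space of finite covering dimension, and let $\rho\colon\A\to\Homeo(Y)$ be a homomorphism.
\begin{enumerate}[label=(\roman*)]
\item For every $y\in Y$ there is a unique finite, possibly empty, set $Q(y)\subset M$ such that
\[\A(M\setminus Q(y))\le\St_\A(y)\le\St_\A(Q(y)).\]
\item The action $\A\times Y\to Y$ is continuous for the $C^\infty$ topology on $\A$.
\item If $Y_k=\{y\colon|Q(y)|=k\}$ is non-empty, then $km\le\dim Y$, and $Q\colon Y_k\to\Conf_k(M)$ is an equivariant, locally trivial bundle.
\end{enumerate}
In particular, $\rho$ is trivial if $\dim Y<m$.
\end{thm}

The last sentence answers Ghys's question in the three geometries. For smooth actions, the bundles $Y_k$ fit together.

\begin{thm}\label{t-smooth}
Let $N$ be a closed smooth manifold and let $\rho\colon\A\to\Diff^\infty(N)$ be a non-trivial homomorphism. Then $Q$ is a continuous surjection $N\to M^{[k]}$, for some $k\ge1$ with $km\le\dim N$. If $\dim N<2m$, it is a fibre bundle over $M$. If $\dim N=m$, it is a smooth finite covering and $\A$ acts by lifts.
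\end{thm}

Finite dimension is needed in Theorem \ref{t-support}: the compact space of probability measures on $M$ has points with trivial stabiliser. Nor can $\A$ be replaced by the whole identity component. Composing the flux $\Symp_0(\mathbb T^2)\to\mathbb T^2$ with a discontinuous automorphism of $\mathbb T^2$ gives a discontinuous action by translations.

\subsection{Confined subgroups}
A subgroup of a group $G$ is \textbf{confined} if some finite subset of $G\setminus\{1\}$ meets all its conjugates. For $Q$ finite, $\A(M\setminus Q)$ is confined in $\A$: choose a non-trivial element of $\A(B)$ for each of $|Q|+1$ disjoint balls $B$.

Our strategy is the one that Matte Bon \cite{MB} introduced for topological full groups. He uses asymptotic dimension to show that the stabilisers of an action are confined. A commutator argument, going back to \cite{LBMB}, then places each of them between two subgroups attached to a finite set. This produces an equivariant map to a symmetric power.

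We follow these steps with covering dimension in place of asymptotic dimension. The obstacle is that covering dimension is detected by continuous cubes, and an abstract homomorphism need not send any flow to a continuous path. Our main new tool is Theorem \ref{t-paths}. It says that, nevertheless, every element of $\rho(\A(U))$ is joined to the identity by a path in the closure of this group. The path is built by splitting a commutator into commutators of smaller and smaller support. No bound on their number is required. This matters because Hamiltonian groups need not be uniformly perfect \cite{EP}.

\subsection*{Some related work}
Rubin \cite{Rubin} raised the general problem of passing from isomorphisms to embeddings of transformation groups. Hurtado's proof rests on distortion, obtained by shrinking supports, which is not possible when a volume is preserved. Chen and Mann \cite{CM1} classified the orbits of all actions of $\Homeo_0(M)$, and of continuous actions of $\Diff^r_0(M)$, on finite-dimensional complexes. They also obtained a fibre bundle when $\dim N<2\dim M$. Theorems \ref{t-support} and \ref{t-smooth} are modelled on their results, and the dimension count in \S\ref{s-confined} is close to their treatment of closed subgroups of finite codimension. In \cite{CM2} they removed the continuity assumption for one-dimensional targets. The use of infinite products in \S\ref{s-small} comes from work on automatic continuity by Rosendal and Solecki, Rosendal, and Mann \cite{RS,Ros,Mann}; see also \cite{CM2}.

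\subsection*{Organisation of the paper}
In \S\ref{s-prel} we collect the classical facts that we use. In \S\ref{s-paths} we construct paths in the closure of the image of a homomorphism. In \S\ref{s-confined} we describe the stabilisers, and in \S\ref{s-support} we complete the proof of the Support Theorem. Smooth actions are studied in \S\ref{s-smooth}. The Structure Theorem and its applications are proved in \S\ref{s-ham}.

\section{General preliminaries}\label{s-prel}

\subsection{Potentials and the groups $\A(U)$}
Fix a Riemannian metric on $M$. Let $\G$ be the Polish group of all $C^\infty$ diffeomorphisms of $M$ that preserve the given structure, and let $\G_U$ be the subgroup of elements whose (closed) support lies in $U$. We set $[a,b]=aba^{-1}b^{-1}$.

A \textbf{potential} is a function in case (S), an $(m-2)$-form in case (V), and a section of $TM/\xi$ in case (C). A potential $f$ defines a structure-preserving vector field $X_f$. This is, respectively, the Hamiltonian field of $f$, the field with $\iota_{X_f}\mathrm{vol}=df$, and the contact field that projects to $f$. The map $f\mapsto X_f$ is linear, commutes with $\G$, and does not increase supports. Potentials can be multiplied by cut-off functions.

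A smooth time-dependent potential generates an isotopy $\phi^t_f$, and
\begin{equation}\label{e-composition}
(\phi^t_e)^{-1}\phi^t_f\quad\text{is generated by}\quad(\phi^t_e)^*(f_t-e_t).
\end{equation}
In cases (V) and (C) every potential is called normalised. For a non-empty connected open set $U$, let $\A(U)$ be the group of time-one maps of normalised potentials with compact support in $[0,1]\times U$. Then $\A(M)=\A$, and $g\A(U)g^{-1}=\A(gU)$ for $g\in\G$. We use four classical facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{f-simple} \emph{The group $\A(U)$ is simple.} In case (S) it is $\Ham(M)$ or the kernel of the Calabi homomorphism of $U$, and this is Banyaga's theorem \cite{Ban78}. In case (V) it is the kernel of the flux of $U$, and the theorem is Thurston's \cite[Ch.~5]{Ban97}. Case (C) is due to Rybicki \cite{Ryb}.

\item\label{f-trans} \emph{Every tangent vector at a point of $U$ is a value of $X_f$, for some normalised autonomous $f$ supported in $U$.} Hence $\A(U)$ is uncountable and transitive on $U$. As $m\ge2$, finite sets do not disconnect $U$, so $\A(U)$ is $k$-transitive for all $k$.

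\item\label{f-local} \emph{The group $\A$ is closed in $\G$. If $g_j\to1$ in $\A$, then $g_j=\phi^1_{f_j}$ with $f_j$ normalised and $f_j\to0$ in the $C^\infty$ topology on $[0,1]\times M$.} This follows from Weinstein's chart in case (S), Moser's argument in case (V), and Lychagin's chart in case (C); see \cite{Ban97,Ryb}. The first two cases also use that the flux group is discrete. In case (S) this is Ono's theorem \cite{Ono}. In case (V) the flux group lies in $\mathrm{vol}(M)\cdot H^{m-1}(M;\mathbb Z)$.

\item\label{f-euler} \emph{Let $g_s$ be a smooth path in $\G$ with $g_0=1$ and initial velocity $X$. As $s\to0^+$, the maps $g_s^{\lfloor t/s\rfloor}$ converge in $\G$ to the time-$t$ map of $X$, uniformly for $t\in[0,1]$.} This is the convergence of Euler's method, with all derivatives.
\end{enumerate}

We also need the usual double commutator identity.

\begin{lemma}\label{l-double}
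If $a,b\in\G_B$ and $\tau\in\G$ satisfies $\tau B\cap B=\varnothing$, then $[a,b]=[[a,\tau],b]$. Consequently, every point of a connected open set $U$ has a neighbourhood $B\subset U$ such that $[\G_B,\G_B]\le\A(U)$.
\end{lemma}
\begin{proof}
We have $[a,\tau]=aa'$, where $a'$ is supported in $\tau B$ and so commutes with $a$ and $b$. This gives the identity. For the second claim, take $\tau\in\A(U)$ and use that $\G_U$ normalises $\A(U)$.
\end{proof}

\subsection{Homeomorphism groups and dimension}
Let $(Y,d)$ be a compact metric space. For $u\in\Homeo(Y)$ put $\|u\|=\sup_y d(uy,y)$. This function is symmetric and subadditive. The formula
\[D(u,v)=\|vu^{-1}\|+\|u^{-1}v\|\]
defines a complete separable metric, which induces the usual topology of $\Homeo(Y)$.

\begin{lemma}\label{l-cube}
Suppose that $\dim Y\le n$ and let $F\colon[0,1]^{n+1}\to Y$ be continuous. Then the images of some two opposite faces intersect.
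\end{lemma}
\begin{proof}
Otherwise $Y$ has a finite open cover, no member of which meets the images of two opposite faces. Refine it to a cover of multiplicity at most $n+1$. Its preimage contradicts Lebesgue's covering theorem, which says that a finite open cover of $[0,1]^{n+1}$ with no member meeting two opposite faces has multiplicity at least $n+2$ \cite[Ch.~IV]{HW}.
\end{proof}

\section{Small commutators and paths}\label{s-paths}

\emph{In this section $Y$ is any compact metric space and $\rho\colon\A\to\Homeo(Y)$ is a homomorphism.} We write $|g|=\|\rho(g)\|$. By separability, for every $\varepsilon>0$ the group $\A$ is a countable union of sets $E$ such that $|g^{-1}g'|<\varepsilon$ for all $g,g'\in E$. We fix such a family for each $\varepsilon$ and call its members the $\varepsilon$-\textbf{pieces}.

\subsection{Commutators with small support}\label{s-small}

\begin{prop}\label{p-small}
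Let $u_j,v_j\to1$ in $\G$, and assume that the diameters of $\supp(u_j)$ and $\supp(v_j)$ tend to $0$. Then $[u_j,v_j]\in\A$ for large $j$, and $|[u_j,v_j]|\to0$.
\end{prop}

Say that an open set $B$ is $\varepsilon$-\textbf{good} if $[\G_B,\G_B]\le\A$ and there is a neighbourhood $O$ of $1$ in $\G$ such that $|[a,b]|\le\varepsilon$ for all $a,b\in O\cap\G_B$. Open subsets of an $\varepsilon$-good set are $\varepsilon$-good.

\begin{lemma}\label{l-good}
For every $\varepsilon>0$, every point of $M$ has an $\varepsilon$-good neighbourhood.
\end{lemma}

\begin{proof}
\emph{Step 1. Every non-empty open set $U$ contains a non-empty $10\varepsilon$-good set.}

After shrinking $U$, choose $s\in\A$ with $sU\cap U=\varnothing$. Then $[\G_U,\G_U]\le\A$. Let $U_n\subset U$, $n\in\N$, be disjoint balls. Two distinct elements of the uncountable group $\A(U_n)$ lie in the same $\varepsilon$-piece. So there is $\tau_n\in\A(U_n)\setminus\{1\}$ with $|\tau_n|<\varepsilon$. Choose a ball $B_n\subset U_n$ with $\tau_nB_n\cap B_n=\varnothing$.

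Suppose that no $B_n$ is $10\varepsilon$-good. Then there are $a_n,b_n\in\G_{B_n}$, arbitrarily close to $1$, with $|[a_n,b_n]|>10\varepsilon$. Since $\G$ is Polish, we may choose them inductively so that
\[\alpha_S=\prod_{n\in S}a_n\qquad\text{and}\qquad\beta_S=\prod_{n\in S}b_n\]
converge for every $S\subset\N$. The elements $\alpha'_S=[\alpha_S,s]$ and $\beta'_S=[\beta_S,s]$ belong to $\A$, and agree on $U$ with $\alpha_S$ and $\beta_S$.

There are uncountably many sets $S$. Hence there are $S\ne T$ for which $\alpha=(\alpha'_T)^{-1}\alpha'_S$ and $\beta=(\beta'_T)^{-1}\beta'_S$ satisfy $|\alpha|,|\beta|<\varepsilon$. We may assume that some $n$ lies in $S\setminus T$. Then $\alpha$ and $\beta$ agree on $U_n$ with $a_n$ and $b_n$. As $\tau_n$ is supported in $U_n$, Lemma \ref{l-double} gives
\[[[\alpha,\tau_n],\beta]=[[a_n,\tau_n],b_n]=[a_n,b_n].\]
Thus $|[a_n,b_n]|<10\varepsilon$, a contradiction.

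\smallskip
\emph{Step 2. Every $x\in M$ has a $12\varepsilon$-good neighbourhood.}

The group $\A$ is transitive. By Baire's theorem, $Ex$ is somewhere dense for some $\varepsilon$-piece $E$. Take $e\in E$, and a non-empty open set in which $e^{-1}Ex$ is dense. By Step 1 it contains a non-empty $10\varepsilon$-good set $B$. Choose $w\in e^{-1}E$ with $wx\in B$. Since $|w|<\varepsilon$, the set $w^{-1}B$ is $12\varepsilon$-good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-small}]
Cover $M$ by finitely many $\varepsilon$-good sets. If the supports of $u_j$ and $v_j$ are disjoint, their commutator is trivial. Otherwise, for large $j$, both supports lie in one member of the cover, and $|[u_j,v_j]|\le\varepsilon$.
\end{proof}

\subsection{Thin paths}
Given a continuous path $a\colon[0,1]\to\G$ with $a(0)=1$ and an interval $I=[s,t]$, we write $a_I=a(t)a(s)^{-1}$.

\begin{defin}
The path $a$ is \textbf{thin} if there are successively finer finite partitions $P_0=\{[0,1]\},P_1,P_2,\dots$ of $[0,1]$ into closed intervals, with mesh tending to $0$, such that the following holds. For every $n\ge1$ and $I\in P_n$, the supports of all the $a_{I'}$ with $I'\subset I$ lie in one set of diameter at most $2^{-n}$. The members of $P_n$ are the intervals of \textbf{level} $n$ for $a$.
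\end{defin}

\begin{lemma}\label{l-thin}
For every autonomous potential $f$, the path $\phi^t_f$ is a uniform limit of thin paths supported in $\supp(f)$.
\end{lemma}
\begin{proof}
Fix a complete metric on $\G$ and $\eta>0$. We construct partitions $P_n$ and paths $a^n$, where $a^n$ follows the flow of an autonomous potential $f_I$ on each $I\in P_n$. Start with $a^0(t)=\phi^t_f$.

Given $I\in P_n$, use a partition of unity to write $f_I=f_1+\dots+f_k$, with supports inside $\supp(f_I)$ and of diameter at most $2^{-n-1}$. Cut $I$ into $kl$ equal intervals, and assign to them the potentials $kf_1,\dots,kf_k$ cyclically. This defines $P_{n+1}$ and $a^{n+1}$. By \ref{f-euler}, applied to $g_s=\phi^s_{f_k}\cdots\phi^s_{f_1}$, we can take $l\ge2$ so large that $a^{n+1}$ is uniformly $\eta2^{-n-1}$-close to $a^n$.

The paths $a^n$ converge to a continuous path $a$ which is $\eta$-close to $a^0$. If $I'\subset I\in P_n$, then $a^{n'}_{I'}$ is supported in $\supp(f_I)$ for all $n'\ge n$. Hence so is $a_{I'}$.
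\end{proof}

\subsection{Subdividing a commutator}\label{s-subdivision}
Let $U$ be a non-empty connected open set, and let $B\subset U$ be a ball with $[\G_B,\G_B]\le\A(U)$. Choose two autonomous potentials supported in $B$ whose time-one maps do not commute; for instance, let the first map displace the support of the second. By Lemma \ref{l-thin} there are thin paths $a,b$, supported in a compact subset of $B$, such that
\[\gamma:=[a(1),b(1)]\neq1.\]
Let $L\subset\G_B$ be the set of all $a_I^{\pm1}$ and $b_I^{\pm1}$, where $I$ is a closed subinterval of $[0,1]$, possibly a point. It is compact and contains $1$.

A \textbf{move} of level $n$ is a quadruple $(g,I,J,h)$, where $g,h\in\G_B$ and $I,J$ are intervals of level $n$ for $a$ and $b$ respectively. Its \textbf{start} is $ga_Ib_Jh$ and its \textbf{end} is $gb_Ja_Ih$. The start equals $g[a_I,b_J]g^{-1}$ times the end. The \textbf{initial move} has level $0$, with $g=1$ and $h=a(1)^{-1}b(1)^{-1}$. It goes from $\gamma$ to $1$.

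A move can be subdivided into moves of any higher level. Cut $I$ and $J$ into intervals $I_1,\dots,I_k$ and $J_1,\dots,J_l$ of that level, numbered from right to left. Put
\[a_i=a_{I_i},\quad b_j=b_{J_j},\quad A_i=a_1\cdots a_i,\quad B_j=b_1\cdots b_j,\]
so that $A_k=a_I$ and $B_l=b_J$. In the word $a_1\cdots a_kb_1\cdots b_l$, carry $b_1$ to the left across the letters $a_i$, one at a time. Then do the same with $b_2$, and so on. The successive values, which we call the \textbf{vertices} of the subdivision, are
\[v_{i,j}=g\,B_{j-1}\,A_i\,b_j\,(A_i^{-1}a_I)\,(B_j^{-1}b_J)\,h.\]
The passage from $v_{i,j}$ to $v_{i-1,j}$ is a move $(g',I_i,J_j,h')$, with
\begin{equation}\label{e-growth}
g'=gB_{j-1}A_{i-1}\in gL^2,\qquad h'=(A_i^{-1}a_I)(B_j^{-1}b_J)h\in L^2h.
\end{equation}
These inclusions do not depend on $k$ or $l$, because a product of consecutive increments is again an increment. If $v=ga_Ib_Jh$ is the start of the original move, then
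\begin{equation}\label{e-vertex}
v_{i,j}v^{-1}=(gB_{j-1})[A_i,b_j](gB_{j-1})^{-1}\cdot g[a_I,B_j]^{-1}g^{-1}.
\end{equation}
So every vertex differs from $v$ by only two commutators, however fine the subdivision is.

As a first use, we recover the fragmentation property in the form that we need.

\begin{lemma}\label{l-frag}
If $\mathcal W$ is a cover of $U$ by connected open subsets, then the groups $\A(W)$, $W\in\mathcal W$, generate $\A(U)$.
\end{lemma}
\begin{proof}
Let $\A_{\mathcal W}$ be the group that they generate. Subdividing the initial move to level $n$ writes $\gamma$ as a product of commutators $[wa_Iw^{-1},wb_Jw^{-1}]$ with $w\in L^2$. The set $L^2$ is equicontinuous. Hence, for large $n$, each non-trivial factor is a commutator of elements supported in one set of small diameter, inside a fixed compact subset of $U$. Lemma \ref{l-double} gives $\gamma\in\A_{\mathcal W}$. The intersection of the groups $\A_{\mathcal W}$ over all covers is therefore a non-trivial normal subgroup of $\A(U)$, and we conclude by \ref{f-simple}.
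\end{proof}

Let $H(U)$ denote the closure of $\rho(\A(U))$ in $\Homeo(Y)$.

\begin{thm}\label{t-paths}
Every element of $\rho(\A(U))$ is joined to the identity by a continuous path in $H(U)$.
\end{thm}
\begin{proof}
The elements of $\A(U)$ whose image has this property form a normal subgroup. By \ref{f-simple}, it is enough to treat $\gamma$.

There are levels $0=n_0<n_1<n_2<\cdots$ such that, for $p\ge1$,
\begin{equation}\label{e-level}
|w[a_I,b_J]w^{-1}|\le2^{-p}
\end{equation}
whenever $w\in L^{2p+5}$ and $I,J$ are contained in intervals of level $n_p$. Indeed, $L^{2p+5}$ is compact. As the level tends to infinity, the elements $wa_Iw^{-1}$ and $wb_Jw^{-1}$ therefore tend to $1$, and the diameters of their supports tend to $0$, uniformly in $w,I,J$. So Proposition \ref{p-small} applies.

Let $\mathcal C_0$ consist of the initial move. Let $\mathcal C_{p+1}$ be obtained by subdividing each move of $\mathcal C_p$ to level $n_{p+1}$. Each $\mathcal C_p$ is a chain of moves from $\gamma$ to $1$, and all starts and ends lie in $[\G_B,\G_B]\le\A(U)$. By \eqref{e-growth}, every move $(g,I,J,h)$ of $\mathcal C_p$ has $g,h\in L^{2p+2}$.

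Consider such a move, with $p\ge1$. Let $v$ be its start and $v'$ a vertex of its subdivision. By \eqref{e-vertex} and \eqref{e-level} we have $|v'v^{-1}|\le2\cdot2^{-p}$. The element $v^{-1}v'$ is given by the right-hand side of \eqref{e-vertex}, with $g$ replaced by $v^{-1}g=h^{-1}b_J^{-1}a_I^{-1}\in L^{2p+4}$. So it obeys the same bound, and
\begin{equation}\label{e-cauchy}
D(\rho(v),\rho(v'))\le4\cdot2^{-p}.
\end{equation}

Give the initial move the time interval $[0,1)$. At each stage, divide the time interval of a move equally, and in order, among the moves of its subdivision. Let $F_p\colon[0,1]\to H(U)$ be the step function whose value on the interval of a move of $\mathcal C_p$ is the image under $\rho$ of its start, with $F_p(1)=1$. By \eqref{e-cauchy}, the jumps of $F_p$ and the uniform distance from $F_p$ to $F_{p+1}$ are at most $4\cdot2^{-p}$. Since $D$ is complete, the $F_p$ converge uniformly. The limit is continuous because the jumps tend to $0$, and it joins $\rho(\gamma)$ to the identity.
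\end{proof}

\section{Stabilisers are confined}\label{s-confined}

\emph{In this section $Y$ is a compact metric space of dimension $n<\infty$ and $\rho\colon\A\to\Homeo(Y)$ is a homomorphism.} Note that $H(U)$ and $H(U')$ commute when $U$ and $U'$ are disjoint.

\begin{thm}\label{t-confined}
Let $U_0,\dots,U_n$ be disjoint non-empty connected open subsets of $M$. Then every $y\in Y$ is fixed by one of the groups $\A(U_i)$. In particular, $\St_\A(y)$ is confined.
\end{thm}

\begin{proof}
\emph{Step 1. There is an index $i$ with the following property: for every $g\in\A(U_i)$ there exists $z\in\prod_{j\ne i}H(U_j)$ such that $\rho(g)z$ fixes $y$.}

Suppose not, and choose for each $i$ an element $g_i\in\A(U_i)$ for which this fails. By Theorem \ref{t-paths}, there is a path $p_i$ in $H(U_i)$ from the identity to $\rho(g_i)$. Apply Lemma \ref{l-cube} to
\[F(t_0,\dots,t_n)=p_0(t_0)\cdots p_n(t_n)\,y.\]
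We obtain $i$ and $t,t'$ with $t_i=1$, $t'_i=0$ and $F(t)=F(t')$. Then $\rho(g_i)\prod_{j\neq i}p_j(t'_j)^{-1}p_j(t_j)$ fixes $y$, a contradiction.

\smallskip
\emph{Step 2. For this index, the subgroup $K=\A(U_i)\cap\St_\A(y)$ is normal in $\A(U_i)$.}

Let $g\in\A(U_i)$, and let $z$ be given by Step 1. For $h\in K$, the conjugate of $\rho(h)$ by $\rho(g)z$ fixes $y$. It equals $\rho(ghg^{-1})$, since $z$ centralises $H(U_i)$.

\smallskip
\emph{Step 3. The subgroup $K$ is non-trivial.}

Apply Step 1 again, to $n+1$ disjoint balls in $U_i$, and let $B$ be the ball that it selects. Take non-commuting elements $g,g'\in\A(B)$. The first application gives $z$, centralising $H(U_i)$, such that $\rho(g)z$ fixes $y$. The second gives $z'\in H(U_i)$, centralising $H(B)$, such that $\rho(g')z'$ fixes $y$. Then
\[[\rho(g)z,\rho(g')z']=[\rho(g),\rho(g')z']=\rho([g,g'])\]
fixes $y$, so $[g,g']\in K$.

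\smallskip
By \ref{f-simple}, $K=\A(U_i)$. Since $y$ was arbitrary, a set consisting of one non-trivial element from each $\A(U_j)$ meets every conjugate of $\St_\A(y)$.
\end{proof}

\begin{defin}
The \textbf{support} $Q(y)$ of a point $y\in Y$ is the set of all $x\in M$ which have no connected open neighbourhood $U$ with $\A(U)\le\St_\A(y)$.
\end{defin}

\begin{cor}\label{c-Q}
The map $Q$ is equivariant, and $|Q(y)|\le n$. For a connected open set $U$, the group $\A(U)$ fixes $y$ if and only if $U\cap Q(y)=\varnothing$. Moreover $Q$ is lower semicontinuous: the set $\{y\colon Q(y)\cap U\ne\varnothing\}$ is open.
\end{cor}
\begin{proof}
Equivariance follows from the definition, the bound from Theorem \ref{t-confined}, and the criterion from Lemma \ref{l-frag}. The last set is the complement of the fixed point set of $\A(U)$.
\end{proof}

\section{The Support Theorem}\label{s-support}

\subsection{Proof of Theorem \ref{t-support}}
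Adding one point to a non-empty separable metrisable space does not change its dimension \cite[Ch.~III]{HW}. We may therefore pass to the one-point compactification, and work in the setting of \S\ref{s-confined}.

\begin{proof}[Proof of (i)]
The two inclusions follow from Corollary \ref{c-Q}. If $Q'$ is another finite set satisfying them, then $\A(M\setminus Q(y))$ preserves $Q'$. Hence $Q'\subset Q(y)$ by \ref{f-trans}. The opposite inclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of (ii)]
Suppose that $\rho$ is discontinuous. Then there are $\eta>0$, elements $g_j\to1$ of $\A$, and points $y_j$ with $d(\rho(g_j)y_j,y_j)>\eta$. The sets $Q(y_j)$ are non-empty. After passing to a subsequence, they converge to a set $F$ with $1\le|F|\le n$. Write $g_j=\phi^1_{f_j}$ as in \ref{f-local}. We will reproduce $g_j$ near $F$ by $|F|$ small commutators.

Put $\varepsilon=\eta/n$. By Lemma \ref{l-good}, choose disjoint $\varepsilon$-good balls $B_x$ around the points $x\in F$, with a common neighbourhood $O\subset\G$. Choose $\tau_x\in\A(B_x)\cap O$ moving $x$. Let $B'_x\subset B_x$ be a neighbourhood of $x$ with $\tau_xB'_x\cap B'_x=\varnothing$, and let $\chi_x$ be a function supported in $B'_x$ and equal to $1$ near $x$. Let $u^t_{j,x}$ be the flow of $\chi_xf_j$, and set
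\[k^t_j=\prod_{x\in F}[u^t_{j,x},\tau_x].\]
For large $j$ we have $u^1_{j,x}\in O$, and hence $|k^1_j|\le n\varepsilon=\eta$.

The isotopy $k^t_j$ is generated by the potential
\[e_j=\sum_{x\in F}\Big(\chi_xf_j-(\tau_x)_*(u^t_{j,x})^*(\chi_xf_j)\Big).\]
This potential is normalised, since in case (S) the two terms of each summand have the same integral. It agrees with $f_j$ on a neighbourhood of $F$ which does not depend on $j$ or $t$. By \eqref{e-composition}, the isotopy $(k^t_j)^{-1}\phi^t_{f_j}$ is generated by the normalised potential $(k^t_j)^*(f_j-e_j)$. As $k^t_j\to1$ uniformly, for large $j$ this vanishes on a fixed neighbourhood of $F$, and hence near $Q(y_j)$.

Thus $(k^1_j)^{-1}g_j$ belongs to $\A(M\setminus Q(y_j))$, and fixes $y_j$. It follows that $\rho(g_j)y_j=\rho(k^1_j)y_j$ is within distance $\eta$ of $y_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of (iii)]
A lower semicontinuous map whose values all have $k$ points is continuous, so $Q$ is continuous on $Y_k$. Fix $Q_0\in\Conf_k(M)$, and disjoint balls around its points. In each ball, \ref{f-trans} provides $m$ flows in $\A$ whose generators form a basis at the centre. For $t\in\R^{km}$, let $\psi(t)$ be the product of these $km$ flows, in a fixed order, at the times given by $t$.

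The map $t\mapsto\psi(t)Q_0$ is a diffeomorphism from a neighbourhood $T$ of $0$ onto a neighbourhood $T'$ of $Q_0$. Let $\theta$ be its inverse. By (ii), the map
\begin{equation}\label{e-chart}
T\times Q^{-1}(Q_0)\to Q^{-1}(T'),\qquad(t,z)\mapsto\rho(\psi(t))z
\end{equation}
is continuous. It has the continuous inverse $y\mapsto(t,\rho(\psi(t))^{-1}y)$, where $t=\theta(Q(y))$. This proves local triviality. If $Y_k\neq\varnothing$, then all fibres are non-empty by \ref{f-trans}. So $Y$ contains a cube of dimension $km$.
\end{proof}

\subsection{Targets of the same dimension}

\begin{cor}\label{c-measure}
In case (S) or (V), let $\A$ act non-trivially by homeomorphisms on a closed topological $m$-manifold $N$, preserving a finite Borel measure of full support. Then $Q\colon N\to M$ is a finite covering.
\end{cor}
\begin{proof}
We have $|Q(y)|\le1$, and the set $N_1$ where $|Q(y)|=1$ is open and non-empty. By invariance of domain, each slice $T\times\{z\}$ in \eqref{e-chart} has open image. So $N_1\to M$ is a covering. Let $N'$ be a component of $N_1$.

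In a volume-preserving chart of $M$, small translations are locally given by flows in $\A$. Hence the measure is locally translation invariant in the lifted charts. On $N'$ it is therefore a positive multiple of the lifted volume. Since the measure is finite, $N'\to M$ has finite degree. Thus $N'$ is compact and open, and $N'=N$.
\end{proof}

\section{Rigidity of smooth actions}\label{s-smooth}

\emph{In this section $N$ is a closed smooth manifold and $\rho\colon\A\to\Diff^\infty(N)$ is a non-trivial homomorphism.}

\subsection{The infinitesimal action}
By Theorem \ref{t-support}, the graph of $\rho$ is closed in $\A\times\Diff^\infty(N)$. Both groups are Polish, so $\rho$ is continuous for the $C^\infty$ topologies.

Let $\mathfrak a$ be the Fr\'echet Lie algebra of the vector fields $X_f$, and write $\phi^t_X$ for the flow of $X\in\mathfrak a$. A continuous action of a Lie group by $C^\infty$ diffeomorphisms is a $C^\infty$ action \cite[\S5.2]{MZ}. So $\rho(\phi^t_X)$ is the flow of a smooth vector field $\widehat X$ on $N$. By Corollary \ref{c-Q},
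\begin{equation}\label{e-vanish}
\widehat X(y)=0\quad\text{if $X$ has a normalised potential which vanishes near $Q(y)$.}
\end{equation}

\begin{prop}\label{p-lie}
The map $X\mapsto\widehat X$ is a continuous homomorphism of Lie algebras. If an isotopy $\phi^t$ is generated by a smooth family $X_t\in\mathfrak a$, then $\rho(\phi^t)$ is generated by $\widehat{X_t}$.
\end{prop}
\begin{proof}
Let $g_s$ be a smooth path in $\A$ with $g_0=1$ and initial velocity $X\in\mathfrak a$. We claim that, for every $y$, the curve $s\mapsto\rho(g_s)y$ has derivative $\widehat X(y)$ at $0$. The estimate is the classical one of Bochner and Montgomery.

Work in a chart around $y$, and fix $\eta\in(0,1/2)$. For $s,\delta>0$, put $h=\rho(g_s)$ and $l=\lfloor\delta/s\rfloor$. If $\delta$ and then $s$ are small enough, \ref{f-euler} and the continuity of $\rho$ show that the derivatives of $h,h^2,\dots,h^l$ are $\eta$-close to the identity near $y$. Summing the differences $h^i(h(y))-h^i(y)$ over $0\le i<l$ gives
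\[\big|h^l(y)-y-l\,(h(y)-y)\big|\le\eta\,l\,|h(y)-y|.\]
As $s\to0^+$, we have $ls\to\delta$ and $h^l(y)\to\rho(\phi^\delta_X)y$. So $(h(y)-y)/s$ stays bounded, and each of its limit points $w$ satisfies
\[\Big|\frac{\rho(\phi^\delta_X)y-y}{\delta}-w\Big|\le\eta|w|.\]
Letting $\delta$ and then $\eta$ tend to $0$ gives $w=\widehat X(y)$. The same argument applies to $g_{-s}$, and the claim follows.

Taking $g_s=\phi^s_X\phi^s_{X'}$ shows that $X\mapsto\widehat X$ is additive, and it is clearly homogeneous. Embed $N$ in a Euclidean space. For each $y$, the linear map $X\mapsto\widehat X(y)$ is the pointwise limit of the continuous maps $X\mapsto l\,(\rho(\phi_X^{1/l})y-y)$. By Baire's theorem it has a point of continuity, and so it is continuous. The closed graph theorem now shows that $X\mapsto\widehat X$ is continuous.

By definition, $\widehat{g_*X}=\rho(g)_*\widehat X$ for $g\in\A$. Differentiating this along a flow shows that brackets are preserved. For the last assertion, apply the claim to $g_s=\phi^{t+s}(\phi^t)^{-1}$.
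\end{proof}

\subsection{Continuity of the support}
The next argument is an infinitesimal version of Thurston's stability argument \cite{Thu}.

\begin{prop}\label{p-upper}
Suppose that $y_j\to y$ in $N$, that $x_j\in Q(y_j)$, and that $x_j\to x$. Then $x\in Q(y)$.
\end{prop}
\begin{proof}
Assume that $x\notin Q(y)$. We may suppose that $Q(y_j)$ converges to a finite set $F$. Choose a ball $B$ around $x$ which contains no other point of $F\cup Q(y)$. Then $\A(B)$ fixes $y$.

We claim that the linear representation of $\A(B)$ on $T_yN$ is trivial. Otherwise it is faithful, by \ref{f-simple}. Choose infinitely many disjoint balls $B_i\subset B$, and non-commuting elements $g_i,h_i\in\A(B_i)$. The matrices of the $g_i$ are linearly independent, since $h_i$ commutes with all of them except $g_i$. This is impossible. It follows that $\widehat X$ and its first derivatives vanish at $y$ whenever $X$ has a normalised potential supported in $B$.

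In standard coordinates near $x$, there is a perfect finite-dimensional Lie algebra $\mathfrak s$ of structure-preserving vector fields whose values span every tangent space. In case (V) take the affine fields of divergence zero. In case (S) take the polynomials of degree at most $2$ with the Poisson bracket, where we keep track of the potentials and not only of their fields. In case (C) take the same polynomials in $(p,q)$, as contact Hamiltonians for $dz-\sum p_i\,dq_i$.

Extend a basis of $\mathfrak s$ from a neighbourhood of $x$ to fields $X_1,\dots,X_d$ with normalised potentials supported in $B$. Since $\mathfrak s$ is perfect, there are constants $\kappa_a^{bc}$ such that each field
\[X_a-\sum_{b,c}\kappa_a^{bc}[X_b,X_c]\]
has a normalised potential with compact support in $B\setminus\{x\}$. (In case (V) the potential is at first only closed near $x$. Its degree is $m-2\ge1$, so we can subtract an exact form to make it vanish there.) For large $j$ this support misses $Q(y_j)$, and \eqref{e-vanish} gives
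\[\widehat X_a(y_j)=\sum_{b,c}\kappa_a^{bc}\,[\widehat X_b,\widehat X_c](y_j).\]

Put $r_j=\max_a|\widehat X_a(y_j)|$. The first derivatives of the $\widehat X_a$ at $y_j$ tend to $0$, so the last identity gives $r_j\le o(1)\,r_j$. Hence $r_j=0$ for large $j$. Then the flow of each $X_a$ fixes $y_j$ and preserves the finite set $Q(y_j)$, so $X_a(x_j)=0$. This is absurd, since the $X_a$ span the tangent spaces near $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-smooth}]
By Corollary \ref{c-Q} and Proposition \ref{p-upper}, the set $\{y\colon Q(y)=\varnothing\}$ is closed and open. It is not all of $N$, so it is empty. The same two results show that $Q$ is continuous for the Hausdorff metric. Let $k=\max_y|Q(y)|$. Theorem \ref{t-support} gives $km\le\dim N$. The image of $Q$ is compact and contains $\Conf_k(M)$, so it equals $M^{[k]}$.

If $\dim N<2m$, then $k=1$ and $Q$ is a bundle over $M$. Suppose that $\dim N=m$. By invariance of domain, the slices in \eqref{e-chart} have open image. So $Q$ is a covering, all orbits are open, and the action is transitive. The maps $t\mapsto\rho(\psi(t))z$ are smooth local inverses of $Q$, and by Sard's theorem they have regular points. Thus $Q$ is a local diffeomorphism somewhere, and hence everywhere by transitivity.
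\end{proof}

\section{Application to Hamiltonian groups}\label{s-ham}

\subsection{Proof of the Structure Theorem}
We are now in case (S). Let $C^\infty_0(U)$ be the space of functions of mean zero with compact support in $U$. The following fact is classical.

\begin{lemma}\label{l-perfect}
If $U$ is connected, every $f\in C^\infty_0(U)$ is a finite sum of Poisson brackets of elements of $C^\infty_0(U)$.
\end{lemma}
\begin{proof}
Since $U$ is connected, $f\omega^{m/2}$ has a primitive with compact support in $U$. Cut the primitive by a partition of unity subordinate to Darboux charts. This writes $f$ as a sum of partial derivatives of functions $h$ with compact support in such charts. Each term has the form $\pm\{h,h'\}$, where $h'$ is supported in the chart and equals a coordinate function near $\supp(h)$. To normalise $h$ and $h'$, add to them bump functions whose supports are disjoint from each other and from those of $h$ and $h'$.
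\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Theorem \ref{t-smooth} provides $k$ and $Q$.

\smallskip
\emph{Step 1. The action is Hamiltonian.}
The fields $\widehat X$ are symplectic. By Proposition \ref{p-lie} and Lemma \ref{l-perfect}, each of them is a sum of brackets of symplectic fields, so it is Hamiltonian. Taking normalised Hamiltonians, we obtain a continuous linear map $f\mapsto\widehat f$ from $C^\infty_0(M)$ to $C^\infty_0(N)$ which preserves Poisson brackets. It satisfies
\begin{equation}\label{e-equivariant}
\widehat{f\circ g}=\widehat f\circ\rho(g)\qquad(g\in\A),
\end{equation}
and $\rho(\phi^t_f)=\phi^t_{\widehat f}$ for time-dependent $f$. It remains to compute $\widehat f$.

\smallskip
\emph{Step 2. For each $y$, there is a distribution $\mu_y$ supported in $Q(y)$ such that $\widehat f(y)=\mu_y(f)$ for all $f\in C^\infty_0(M)$.}
Put $U=M\setminus Q(y)$. If $f,h\in C^\infty_0(U)$, then $d\widehat f$ vanishes at $y$ by \eqref{e-vanish}, so $\{\widehat f,\widehat h\}(y)=0$. By Lemma \ref{l-perfect}, the functional $f\mapsto\widehat f(y)$ vanishes on $C^\infty_0(U)$. Extend it to a distribution on $M$. Its restriction to $U$ is a multiple of the volume form. Subtract this multiple to obtain $\mu_y$.

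\smallskip
\emph{Step 3. The distribution $\mu_y$ has order zero.}
It is a finite sum of derivatives of Dirac masses. Suppose that its order at $x\in Q(y)$ is $r\ge1$. Its principal part at $x$ is then a non-zero homogeneous polynomial $P$ of degree $r$ on $T^*_xM$.

Let $B$ be a Darboux ball centred at $x$ which contains no other point of $Q(y)$. Choose a non-zero linear form $\ell$, and $f\in C^\infty_0(B)$ equal to $\ell^r$ near $x$. Every linear symplectic map $S$ is the derivative at $x$ of some $g\in\A(B)$ fixing $x$, as one sees by cutting off quadratic Hamiltonians. By \eqref{e-equivariant},
\[r!\,|P(\ell\circ S)|=|\mu_y(f\circ g)|=|\widehat f(\rho(g)y)|\le\max_N|\widehat f|.\]
The symplectic group is transitive on non-zero linear forms. So $P$ is bounded, which is absurd. Hence $\mu_y=\sum_{x\in Q(y)}c(y,x)\delta_x$, and this is \eqref{e-main}.

\smallskip
\emph{Step 4. The weights are invariant and bounded.}
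A function of mean zero can take arbitrary values on a finite set. So the weights are determined by $Q$ and \eqref{e-main}, and they are invariant by \eqref{e-equivariant}. Fix $f\in C^\infty_0(M)$ equal to $1$ on a ball $B_1$ and to $0$ on a ball $B_0$. Given $x\in Q(y)$, use \ref{f-trans} to find $g\in\A$ which sends $x$ into $B_1$ and the rest of $Q(y)$ into $B_0$. Then $|c(y,x)|=|\widehat f(\rho(g)y)|\le\max_N|\widehat f|$.

\smallskip
Finally, let $Q'$ be any map as in the statement. If a normalised $f$ vanishes near $Q'(y)$, then $\widehat f$ vanishes near $y$, by continuity of $Q'$. So $\A(M\setminus Q'(y))$ fixes $y$. As $Q'$ is equivariant, Theorem \ref{t-support}(i) gives $Q'=Q$. This proves uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-hofer}]
Let $C$ bound the weights. For normalised $f$ we have $\max|f_t|\le\max f_t-\min f_t$. By \eqref{e-main}, $\rho$ is therefore Lipschitz with constant $2kC$.
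\end{proof}

\subsection{Classification in low dimension}

\begin{proof}[Proof of Theorem \ref{t-low}]
Let $\rho$ be non-trivial. Theorem \ref{t-main} gives $k=1$ and $\dim N\ge\dim M$, which proves (i). Thus $\widehat f=c\cdot(f\circ q)$, where $q\colon N\to M$ is continuous and equivariant. Taking $f=1$ near $q(y)$ shows that $c$ is smooth near $y$.

Suppose that $c(y)=0$. Choose $f$ which vanishes at $q(y)$ and has non-zero differential there. Then $\widehat f(y')=o(d(y,y'))$, so $d\widehat f(y)=0$. The flow of $\widehat f$ fixes $y$, while the flow of $f$ moves $q(y)$. This contradicts equivariance. So $c$ does not vanish, and $q$ is smooth because every $f\circ q=\widehat f/c$ is smooth.

We have $\{c\,(f\circ q),c\,(h\circ q)\}=c\,(\{f,h\}\circ q)$ for normalised $f,h$. The identity is local, so it holds for all $f,h$. Taking $h=1$ gives the first relation in \eqref{e-fibration}, and the second follows. The pair $(q,c)$ closes up since $\rho(1)=1$.

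Conversely, let $(q,c)$ be a weighted fibration and put $\widehat f=c\cdot(f\circ q)$. By \eqref{e-fibration} this map preserves brackets, so it preserves normalisation by Lemma \ref{l-perfect}. Again by \eqref{e-fibration}, the flow of $\widehat f$ preserves $c$ and projects to the flow of $f$. Hence $f\mapsto\widehat f$ respects the composition rule \eqref{e-composition}. If $(q,c)$ closes up, then $\phi^1_f\mapsto\phi^1_{\widehat f}$ is a well-defined non-trivial homomorphism. The two constructions are mutually inverse, by the uniqueness in Theorem \ref{t-main}.

The second relation in \eqref{e-fibration} shows that $q$ is a submersion, and that the Hamiltonian fields of the functions $f\circ q$ span a symplectic subspace at each point. The fibres of $q$ are tangent to its orthogonal complement, so they are symplectic.

In case (ii), $q$ is thus a covering. The first relation says that $c$ is constant, and the second that $\Omega=c\,q^*\omega$. The flow of $\widehat f$ is then the lift of the flow of $f$. It closes up because the orbits of a Hamiltonian loop on a closed manifold are contractible \cite[\S9.1]{MS}.

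In case (iii), let $2d>0$ be the dimension of the fibres. The form $q^*\omega^{m/2}\wedge\Omega^d$ vanishes nowhere, so $q^*[\omega]\neq0$. We have $q^*[\omega]^{m/2+1}=0$, whereas $[\Omega]^{m/2+1}\ne0$. So $q^*[\omega]$ and $[\Omega]$ are linearly independent, and $b_2(N)\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-isom}]
Apply Theorem \ref{t-main} to the isomorphism and to its inverse. The dimensions are equal, so by Theorem \ref{t-low} the isomorphism is given by lifting to a covering $q$, with $\Omega=c\,q^*\omega$. The $2$-transitive group $\Ham(N)$ permutes the fibres of $q$. Hence $q$ is injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-surfaces}]
Clearly (i) implies (ii), and (ii) implies (iii) by Corollary \ref{c-measure}. Assume (iii), and let $q\colon\Sigma_h\to\Sigma_g$ be a smooth covering. By Moser's theorem, after composing $q$ with a diffeomorphism, the area form of $\Sigma_h$ is a constant multiple of $q^*\omega$. Theorem \ref{t-low} gives a non-trivial homomorphism $\Ham(\Sigma_g)\to\Ham(\Sigma_h)$. It is injective by \ref{f-simple}.
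\end{proof}

\end{document}
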